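\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\vp}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\PP}{\operatorname{PP}}
\newcommand{\Hilb}{\operatorname{Hilb}}

\begin{document}

\title{Intersection cohomology of non-rational reductive varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach an intersection cohomology to every polytope that is
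admissible for a finite reflection group, with no rationality or
crystallographic assumption. We prove that it satisfies Poincar\'e
duality, the hard Lefschetz theorem and the Hodge--Riemann relations,
and that its Betti numbers obey the recursion found by Brion and Joshua
for reductive varieties. This solves a problem that they raised, and
extends Karu's theorem on non-rational polytopes.
\end{abstract}

\maketitle

\section{Introduction}

The intersection cohomology of a projective toric variety can be built
from its polytope, and the construction keeps all its Hodge-theoretic
properties when the polytope is not rational. Brion and Joshua
\cite[Section 1]{BJ} asked for such a theory for reductive varieties,
a class that contains the normal equivariant compactifications of
reductive groups. We construct it here. We allow any real polytope, and
also any finite reflection group in place of the Weyl group.

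\medskip

Let $W$ be a finite group generated by reflections of a Euclidean space
$V$. A convex polytope $\delta\subset V$ is {\it admissible} if every
reflection whose wall meets the relative interior $\delta^\circ$ maps
$\delta$ to itself. For example, $W$-stable polytopes and their faces
are admissible, and so are all polytopes in a closed chamber. If $W$ is
the Weyl group of a connected reductive group $G$, then admissible
lattice polytopes, up to $W$, classify the linearized projective
reductive varieties $X_\delta$ of Alexeev and Brion \cite{AB}.

\medskip

The following data make sense for any admissible polytope $\delta$.

\begin{itemize}
\item The set $\cP_\delta$ of $W$-translates of its non-empty faces. The
$W$-orbits in $\cP_\delta$ stand for the $G\times G$-orbits in
$X_\delta$.
\item For a face $\vp$, its pointwise stabilizer $W_\vp$, and the group
$K_\vp$ generated by the reflections whose walls {\it cross} $\vp$, that
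is, have points of $\vp$ strictly on both sides.
\item For a proper face $\vp$, the {\it link} $\delta/\vp$, an admissible
polytope for $W_\vp$ (see \ref{links}).
\end{itemize}

For a reflection group $U$, let $U(q)$ be the generating polynomial of
the length function, and $\nu(U)=\deg U(q)$ the number of reflections.
Put
$$
n_\vp=\dim\vp+2\nu(W)-2\nu(W_\vp),\qquad
p_\vp(q)=\frac{(q-1)^{\dim\vp}\,q^{\nu(K_\vp)}\,W(q)^2}
{W_\vp(q)^2\,K_\vp(q)}.
$$
These stand for the dimension and the virtual Poincar\'e polynomial of
an orbit. The recursion of Brion and Joshua (see \ref{geom}) is
\begin{equation}\label{rec}
h_\delta=\sum_{\vp\in\cP_\delta/W}p_\vp\,g_{\delta,\vp},\qquad
g_{\delta,\vp}=\tau_{<(n_\delta-n_\vp)/2}\big((1-q)h_{\delta/\vp}\big),
\end{equation}
where $g_{\delta,\delta}=1$ and $\tau_{<c}$ keeps the terms of degree
$<c$.

In \ref{sheaves} we define a {\it minimal sheaf} $\cL^\delta$ on
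$\cP_\delta$. Its sections yield a graded vector space $IH(\delta)$ with
an operator $\ell$ of degree one, and its stalks yield graded vector
spaces $IH(\delta)_\vp$. Our degrees are half the topological ones.

\begin{theorem}\label{main}
Let $W$ be any finite reflection group, $\delta$ any admissible
polytope, and $n=n_\delta$.

(i) There is a canonical symmetric bilinear form on $IH(\delta)$, for
which $\ell$ is self-adjoint and $IH^k(\delta)$ is dual to
$IH^{n-k}(\delta)$.

(ii) The map $\ell^{n-2k}:IH^k(\delta)\to IH^{n-k}(\delta)$ is bijective
for all $k\le n/2$.

(iii) For all $k\le n/2$, the form $(-1)^k\la x,\ell^{n-2k}x\ra$ is
positive definite on the kernel of $\ell^{n-2k+1}$ in $IH^k(\delta)$.

(iv) The Poincar\'e polynomials of $IH(\delta)$ and $IH(\delta)_\vp$ are
$h_\delta$ and $g_{\delta,\vp}$.
\end{theorem}

\begin{corollary}
The coefficients of $g_{\delta,\vp}$ are non-negative. Those of
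$h_\delta$ form a positive, symmetric and unimodal sequence.
\end{corollary}

Three cases were known. For a Weyl group and a lattice polytope, the
corresponding statements on $IH^*(X_\delta)$ follow from Hodge theory
and \cite{BJ}. For $W=1$, the space $IH(\delta)$ is that of Barthel,
Brasselet, Fieseler and Kaup \cite{BBFK} and of Bressler and Lunts
\cite{BL1}, and the theorem is due to Karu \cite{Ka} (see also
\cite{BL2}), after McMullen \cite{McM} for simple polytopes. If $\delta$
is a point, it follows from the work of Elias and Williamson \cite{EW}
and Patimo \cite{Pa}. To our knowledge the theorem is new even for the
convex hull of a free orbit of $H_3$ or $H_4$, which plays the part of a
wonderful compactification. We refer to \cite{BP} for a survey of
intersection cohomology theories with no underlying space.

\medskip

Our sheaves are modelled on those of \cite{BBFK} and \cite{BL1}, but the
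proof does not follow \cite{McM} or \cite{Ka}, and does not use their
theorems. McMullen reduces a simple polytope to a simplex by flips. Here
changes of the polytope do not remove the group, and there is no
elementary case to start from. Instead, we deduce the Hodge--Riemann
relations from those on the boundary, by three lemmas of linear algebra.
Lemma \ref{bochner} handles the analogues of toroidal group
compactifications, Lemma \ref{nakai} their orbit closures, and Lemma
\ref{support} the passage to singular polytopes.

Lemma \ref{bochner} is a version in all degrees of the Bochner method,
which is used in degree one in \cite{SvH} and \cite{Wa}. The middle
degree is settled by computing a signature, as in \cite{BHMPW}. The use
of a resolution and of its perverse filtration goes back to de Cataldo
and Migliorini \cite{dCM}, and we rely on the algebraic form of their
results given by Amini, Huh and Larson \cite{AHL}.

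\medskip

Section 2 contains the definitions. In Section 3 we state the two
Hodge-theoretic results that we quote, and prove the lemmas on linear
algebra and on sheaves. Section 4 treats toroidal polytopes, and Section
5 the general case. Section 6 compares our results with geometry and
gives examples.

\section{Notation and conventions}

\subsection{}

Vector spaces are real. Linear forms have degree one, $M(-k)$ is $M$
with all degrees raised by $k$, and $\Hilb(M)=\sum_k\dim M^k\,q^k$. We
use the standard facts on a finite reflection group $U$ of a space $E$,
for which see \cite{Hu}. Stabilizers of points are generated by
reflections. The ring $\bR[E]^U$ is a polynomial ring with series
$1/((1-q)^{\dim E}U(q))$, and $\bR[E]^{U'}$ is free over it for any
subgroup $U'\subseteq U$.

Let $\vp$ be an admissible polytope, $\beta_\vp$ its barycenter, and
$V_\vp$ the direction of its affine span. A wall that meets $\vp^\circ$
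either contains $\vp$, or crosses it and is orthogonal to a vector of
$V_\vp$. Thus $W_\vp$ acts trivially on $V_\vp$, the group $K_\vp$ acts
trivially on $V_\vp^\perp$, and
$$
N_\vp=W_\vp\times K_\vp
$$
is the stabilizer both of $\beta_\vp$ and of $\vp$.

\begin{lemma}\label{faces}
Let $\vp$ be a face of an admissible polytope $\delta$.

(i) $\vp$ is admissible, $K_\vp\subseteq K_\delta$ and
$W_\vp\supseteq W_\delta$.

(ii) If $\vp$ is also a face of $w\delta$, then $w\in W_\vp K_\delta$.
\end{lemma}

\begin{proof}
(i) If the wall of a reflection $s$ crosses $\vp$, then it crosses
$\delta$. So $s\vp$ is a face of $\delta$. Its relative interior meets
$\vp^\circ$, whence $s\vp=\vp$.

(ii) Two points of $\delta$ that are conjugate under $W$ are conjugate
under $K_\delta$. Indeed, move them by $K_\delta$ into one closed chamber
of $K_\delta$. Then no wall of $W$ separates them strictly, so they lie
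in one closed chamber of $W$ and coincide. Applying this to $\beta_\vp$
and $w^{-1}\beta_\vp$ gives $k\in K_\delta$ with $w^{-1}\vp=k\vp$. Then
$w\in N_\vp k^{-1}\subseteq W_\vp K_\delta$.
\end{proof}

\subsection{}\label{links}

Order $\cP_\delta$ by the face relation, and put
$\Omega_\vp=\{\psi\in\cP_\delta\mid\psi>\vp\}$. Let $\vp$ be a proper face
of $\delta$. The projection of $\delta-\beta_\vp$ to $V_\vp^\perp$
generates a pointed cone. Choose a linear form $f$ on $V_\vp^\perp$ that
is invariant under $W_\vp\cap N_\delta$ and positive at the non-zero
points of this cone. The link $\delta/\vp$ is the section of the cone by
$f=1$. It is admissible for $(V_\vp^\perp,W_\vp)$, because a wall of
$W_\vp$ that meets its relative interior also meets $\delta^\circ$. Its
faces are the $\psi/\vp$ with $\vp<\psi\le\delta$, and
$$
W_{\psi/\vp}=W_\psi,\qquad n_{\psi/\vp}=n_\psi-n_\vp-1.
$$
The map $\psi\mapsto\psi/\vp$ extends to a $W_\vp$-equivariant
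isomorphism $\Omega_\vp\cong\cP_{\delta/\vp}$. Indeed, by Lemma
\ref{faces} (ii), every element of $\Omega_\vp$ is a $W_\vp$-translate of
a face of $\delta$. By the same lemma, for $u\in W_\vp$, each of the
relations $u\psi=\psi'$ and $u(\psi/\vp)=\psi'/\vp$ means that
$u\in W_{\psi'}k$ for some $k\in W_\vp\cap N_\delta$ with $k\psi=\psi'$.

\subsection{}\label{sheaves}

Put $S=\bR[V\times V]^{W\times W}$, and
$$
E_\vp=\{(a,b)\in V\times V\mid a+b\in V_\vp^\perp\},\qquad
A_\vp=\bR[E_\vp]^{W_\vp\times W_\vp}.
$$
As $E_\vp=\{(x,-x)\mid x\in V_\vp\}\oplus(V_\vp^\perp\times V_\vp^\perp)$,
we have
\begin{equation}\label{split}
A_\vp=\bR[V_\vp]\otimes S_\vp,\qquad
S_\vp=\bR[V_\vp^\perp\times V_\vp^\perp]^{W_\vp\times W_\vp}.
\end{equation}
There are restriction maps $A_\vp\to A_\psi$ for $\vp\le\psi$, and the
diagonal action of $w\in W$ gives isomorphisms $A_\vp\to A_{w\vp}$. For a
graded $A_\vp$-module $M$ we put $\overline M=M/(A_\vp)_+M$.

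A {\it sheaf} $\cF$ on $\cP_\delta$ consists of finitely generated graded
$A_\vp$-modules $\cF_\vp$, transitive restriction maps
$\cF_\vp\to\cF_\psi$ that are linear over $A_\vp$, and a compatible
action of $W$ such that $W_\vp$ acts trivially on $\cF_\vp$. The rings
$A_\vp$ form a sheaf $\cA$. If $\Omega\subseteq\cP_\delta$ is upward
closed, then $\Gamma(\Omega,\cF)$ is the space of compatible families
$(s_\psi)_{\psi\in\Omega}$. We put
$$
\Gamma(\cF)=\Gamma(\cP_\delta,\cF)^W,\quad
\cF_{\partial\vp}=\Gamma(\Omega_\vp,\cF)^{W_\vp},\quad
\cF^!_\vp=\ker(\cF_\vp\to\cF_{\partial\vp}).
$$
The first is an $S$-module. The other two are $A_\vp$-modules with an
action of $K_\vp$, and $\cF^!_\vp$ is called the {\it costalk}. For
$\lambda\in\vp$, the function $\la\lambda,a+b\ra$ on $E_\vp$ does not
depend on $\lambda$. These functions form a section
$\ell=\ell_\delta\in\Gamma(\cA)$.

The minimal sheaf $\cL=\cL^\delta$ is defined by descending induction on
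the dimension of $\vp$, one $W$-orbit at a time. Put
$\cL_\delta=A_\delta$. For $\vp<\delta$, put
$\cL_\vp=A_\vp\otimes\overline{\cL_{\partial\vp}}$, and map it to
$\cL_{\partial\vp}$ by means of a graded $K_\vp$-equivariant section of
$\cL_{\partial\vp}\to\overline{\cL_{\partial\vp}}$. Two equivariant
minimal free covers of a module are isomorphic, by lifting, averaging
and Nakayama's lemma. So $\cL$ is unique up to isomorphism. We define
$$
IH(\delta)=\Gamma(\cL)/S_+\Gamma(\cL),\qquad
IH(\delta)_\vp=\overline{\cL_\vp}.
$$
For $\psi\in\cP_\delta$, we extend $\cL^\psi$ by zero from $\cP_\psi$ to
$\cP_\delta$.

\subsection{}\label{poincare}

A {\it Poincar\'e module} of degree $n$ is a finite-dimensional space
$M=\bigoplus_{k=0}^nM^k$ with a non-degenerate symmetric form such that
$\la M^i,M^j\ra=0$ for $i+j\ne n$. An {\it operator} is a self-adjoint
endomorphism of degree one. Operators on the same module are assumed to
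commute. An element $x\in M^k$, $k\le n/2$, is {\it primitive} for $\ell$
if $\ell^{n-2k+1}x=0$. We write HL and HR for the properties (ii) and
(iii) of Theorem \ref{main}, and say that $\ell$ {\it polarizes} $M$ if
both hold.

Three facts follow from the primitive decomposition. Tensor products of
polarized modules are polarized. In a continuous family, the polarized
locus is open and closed in the open set where HL holds. If $n$ is even,
HL holds, and HR holds in degrees $<n/2$, then HR holds in degree $n/2$
if and only if
\begin{equation}\label{sign}
\text{the signature of $M$ equals }\sum_k(-1)^k\dim M^k.
\end{equation}

\section{The key methods}

\subsection{}

We first state the two results that we quote. Let $U$ be the stabilizer
of a point $\beta\in V$, and let $D_U$ be a product of unit linear
equations of the walls that do not contain $\beta$. The map
$f\mapsto\sum_{w\in W/U}w(f/D_U)$ defines a perfect pairing on
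$\bR[V]^U$ with values in $\bR[V]^W$. For $U=1$ this is the classical
duality of the coinvariant algebra. The general case follows by pairing
$U$-invariants with $U$-anti-invariants.

\begin{theorem}\label{flag}
For a suitable sign of $D_U$, multiplication by $\la\beta,\cdot\ra$
polarizes the Poincar\'e module $\bR[V]^U/\bR[V]^W_+\,\bR[V]^U$.
\end{theorem}

This is \cite[Theorems 1.3 and 1.4]{EW} for $U=1$, and
\cite[Theorems 5.1 and 5.2]{Pa} in general, both for the longest coset.

Next, let $\ell$ be an operator on a Poincar\'e module $M$ of degree $n$.
Write $M$ as a direct sum of cyclic graded $\bR[\ell]$-modules. A summand
that runs from degree $i$ to degree $i'$ has {\it level} $i+i'-n$. Let
$P_jM$ be the sum of the summands of level $\le j$, and
$\Gr_jM=P_jM/P_{j-1}M$. If $M'$ has degree $n'$, then an
$\bR[\ell]$-linear map $M\to M'$ of degree $e$ sends $P_jM$ to
$P_{j+2e+n-n'}M'$. In particular the filtration is canonical, and any
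other operator $\eta$ induces maps $\Gr_j\to\Gr_{j+2}$. We have
$\la P_j,P_{j'}\ra=0$ for $j+j'<0$, and $\Gr_j$ is dual to $\Gr_{-j}$.

\begin{theorem}\label{rel}
Assume that $s\ell+t\eta$ polarizes $M$ for all $s,t>0$, and let
$j\ge0$.

(i) The map $\eta^j:\Gr_{-j}M\to\Gr_jM$ is bijective.

(ii) Let $y\in\Gr_{-j}M$ be non-zero of degree $k$, with
$m=n-j-2k\ge0$. If $\eta^{j+1}y=0$ in $\Gr_{j+2}M$ and $\ell^{m+1}y=0$ in
$\Gr_{-j}M$, then $(-1)^k\la y,\eta^j\ell^my\ra>0$.
\end{theorem}

This belongs to the theory of nilpotent orbits of Cattani, Kaplan and
Schmid \cite{CK}, \cite{CKS}. In the present form it is
\cite[Theorems 1.7 and 1.9]{AHL}, where the filtration is shifted by $n$.

\subsection{}

The next lemma is a well-known scaling argument; compare \cite{LaP}.

\begin{lemma}\label{fibration}
Let $B\subseteq M$ be finite-dimensional commutative graded algebras with
$B^0=\bR$ and $M$ free over $B$. Let $I:M\to B$ be $B$-linear of degree
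$-m$, and let $\int$ be a homogeneous linear form on $B$. Assume that
$\int$, $\int\circ I$ and $I$ make $B$, $M$ and $F=M/B_+M$ into
Poincar\'e modules. If $\theta\in B^1$ polarizes $B$ and $\xi\in M^1$
polarizes $F$, then $\theta+t\xi$ polarizes $M$ for small $t>0$.
\end{lemma}

\begin{proof}
A homogeneous basis identifies $M$ with $B\otimes F$. Let $\gamma_t$
multiply $B\otimes F^i$ by $t^i$. As $t\to0$, the operator
$\gamma_t^{-1}(\theta+t\xi)\gamma_t$ tends to
$\theta\otimes1+1\otimes\xi$, and the form
$t^{-m}\la\gamma_tx,\gamma_ty\ra$ tends to the tensor product form. The
limit is polarized, and this is an open condition.
\end{proof}

In the three lemmas below, $M_p$ is a Poincar\'e module of degree $n-p$.
We are given maps $d:M_p\to M_{p+1}$ of degree zero; their adjoints $d^*$
have degree one. Operators act on each $M_p$ and commute with $d$, hence
with $d^*$. One should think of $d$ as restriction to the boundary, and
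of $d^*$ as a Gysin map.

\begin{lemma}\label{bochner}
Let $0\to M_0\to M_1\to M_2$ be a complex, exact at $M_0$ in degrees
$<n/2$ and at $M_1$ in degrees $<n/2-1$. Assume that $d^*d=\ell$ on
$M_0$, that $dd^*+d^*d=\ell$ on $M_1$, and that $\ell$ polarizes $M_1$ and
$M_2$. Then $M_0$ satisfies HL, and HR in all degrees $<n/2$.
\end{lemma}

\begin{proof}
Fix $k$ with $m=n-2k\ge1$. If $x\in M_0^k$ and $\ell^mx=0$, then $dx$ is
primitive and $\la dx,\ell^{m-1}dx\ra=\la x,\ell^mx\ra=0$. So $dx=0$ and
$x=0$. This proves HL.

Put $Q(x,x')=(-1)^k\la x,\ell^mx'\ra$ on the primitive part of $M_0^k$.
If $x$ is primitive, then $\ell^{m+1}dx=0$. Hence
$$
dx=u+\ell v
$$
with unique primitive elements $u\in M_1^k$ and $v\in M_1^{k-1}$. Denote
by $(\,,\,)$ the positive definite forms that HR provides on primitive
elements of $M_1$. Since $\ell^mu=0$, we have
\begin{equation}\label{b1}
Q(x,x')=(u,u')-(v,v').
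\end{equation}
Put $Tx=d^*v$. Then $\ell^{m+1}Tx=d^*\ell^mdx=\ell^{m+1}x=0$, so $Tx$ is
primitive, and
\begin{equation}\label{b2}
Q(Tx,x')=(-1)^k\la v,\ell^mdx'\ra=-(v,v').
\end{equation}
Also $\ell^{m+1}dv=d\ell^mdx=0$, so $dv$ is primitive in $M_2$. Using
$d^*d=\ell-dd^*$ we obtain
\begin{equation}\label{b3}
(v,v)+Q(Tx,Tx)=(-1)^{k-1}\la dv,\ell^mdv\ra\ge0,
\end{equation}
with equality only if $dv=0$.

By (\ref{b1}) and (\ref{b2}), the form $Q((1-2T)x,x')=(u,u')+(v,v')$ is
positive definite, and $T$ is self-adjoint for it. Take an orthogonal
basis of eigenvectors. No eigenvalue is $1/2$, so this basis is also
orthogonal for $Q$, and none of its members is isotropic for $Q$. Let $x$
be one of them, with $Tx=\tau x$, and suppose that
$\varepsilon=Q(x,x)<0$. Then $(u,u)=(1-\tau)\varepsilon$ gives
$\tau\ge1$, while (\ref{b3}) reads $\tau(\tau-1)\varepsilon\ge0$. So
$\tau=1$, $u=0$ and $dv=0$. By exactness $v=dz$ for some $z$, and then
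$x=\ell z$. But now $\varepsilon=\pm\la z,\ell^{m+1}x\ra=0$, a
contradiction.
\end{proof}

\begin{lemma}\label{nakai}
Assume that $d^*d=\xi$ on $M_0$. If $\ell_t=\theta+t\xi$ polarizes $M_1$
for $0<t\le1$, and polarizes $M_0$ for small $t>0$, then $\ell_1$
polarizes $M_0$.
\end{lemma}

\begin{proof}
Otherwise there is a first $t_0\in(0,1]$ at which $M_0$ is not polarized,
and HL fails there. Take $k$ minimal such that $\ell_{t_0}^m$ kills a
non-zero $x\in M_0^k$, where $m=n-2k\ge1$. If $dx=0$, then $\xi x=0$ and
$\ell_t^mx=0$ for all $t$, which is false for small $t$. So $dx$ is
non-zero, and it is primitive for $\ell_{t_0}$. Thus
$f(t)=(-1)^k\la x,\ell_t^mx\ra$ satisfies
$$
f(t_0)=0,\qquad f'(t_0)=m(-1)^k\la dx,\ell_{t_0}^{m-1}dx\ra>0.
$$
For $t$ near $t_0$, HL holds in degree $k-1$. So we may define
$z_t\in M_0^{k-1}$ by $\ell_t^{m+2}z_t=\ell_t^{m+1}x$, and we have
$z_t=O(t-t_0)$. The element $x_t=x-\ell_tz_t$ is primitive for $\ell_t$,
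and
$$
(-1)^k\la x_t,\ell_t^mx_t\ra=f(t)-(-1)^k\la z_t,\ell_t^{m+2}z_t\ra
=f(t)+O((t-t_0)^2).
$$
This is negative for $t$ slightly less than $t_0$, contrary to HR.
\end{proof}

\begin{lemma}\label{support}
Assume that $d^*d=\ell-\eta$ on $M_0$, and that $s\ell+t\eta$ polarizes
$M_0$ and $M_1$ for all $s,t>0$. Filter both modules by means of $\ell$.
Then for $j>0$, the map $d:\Gr_jM_0\to\Gr_{j+1}M_1$ is injective, and the
map $d^*:\Gr_{-j-1}M_1\to\Gr_{-j}M_0$ is surjective.
\end{lemma}

\begin{proof}
The two maps are transposes of each other. By Theorem \ref{rel} (i), it
suffices to show that $d\eta^j:\Gr_{-j}M_0\to\Gr_{j+1}M_1$ is injective.
Its source and target are representations of $\mathfrak{sl}_2$, with
raising operator $\ell$ and with weights given by the degrees, suitably
centered. The map commutes with $\ell$ and preserves weights. So if its
kernel is non-zero, it contains some $y\ne0$ of degree $k$ with
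$\ell^{m+1}y=0$, where $m=n-j-2k\ge0$.

Since $\ell$ preserves the filtration, $d^*d=-\eta$ as maps
$\Gr_iM_0\to\Gr_{i+2}M_0$. Hence $\eta^{j+1}y=-d^*d\eta^jy=0$. Moreover
$dy\in\Gr_{-j+1}M_1$ is killed by $\eta^j$ and $\ell^{m+1}$. In the
equality
$$
(-1)^k\la y,\eta^j\ell^my\ra=-(-1)^k\la dy,\eta^{j-1}\ell^mdy\ra,
$$
Theorem \ref{rel} (ii) now shows that the left side is $>0$ and the
right side is $\le0$.
\end{proof}

\subsection{}

We turn to sheaves. A sheaf $\cF$ is {\it flabby} if all the maps
$\cF_\vp\to\cF_{\partial\vp}$ are surjective. It is {\it pure} if, in
addition, each $\cF_\vp$ is free over $A_\vp$ and $K_\vp$ acts trivially
on $\overline{\cF_\vp}$. Minimal sheaves are flabby by construction. The
following lemma is the analogue of the decomposition theorem of
\cite{BBFK} and \cite{BL1}.

\begin{lemma}\label{decomp}
Every pure sheaf is a finite direct sum of sheaves $\cL^\psi(-k)$.
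\end{lemma}

\begin{proof}
Assume that a pure sheaf $\cF$ has been identified, on the faces of
dimension $>i$, with a sum $\cG$ of sheaves $\cL^\psi(-k)$ with
$\dim\psi>i$. Let $\dim\vp=i$. The free modules $\cF_\vp$ and $\cG_\vp$
both map onto $\cF_{\partial\vp}$, the second one minimally. By lifting
and averaging we obtain $K_\vp$-equivariant maps
$\cG_\vp\to\cF_\vp\to\cG_\vp$ over $\cF_{\partial\vp}$. Their composite is
bijective by Nakayama's lemma. So $\cF_\vp=\cG_\vp\oplus F$, where $F$ is
free and restricts to zero. Since $K_\vp$ acts trivially on
$\overline F$, the module $F$ has an invariant homogeneous basis. Add to
$\cG$ one shifted copy of $\cL^\vp$ for each basis vector, and do this for
one $\vp$ in each orbit.
\end{proof}

\begin{lemma}\label{sections}
Let $\cF$ be flabby and $\Omega$ upward closed. Let $U\subseteq W$ be a
subgroup that preserves $\Omega$ and contains $W_\chi$ for all
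$\chi\in\Omega$.

(i) $\Gamma(\Omega,\cF)^U$ has a filtration with subquotients
$(\cF^!_\chi)^{U\cap K_\chi}$, $\chi\in\Omega/U$.

(ii) If $\ell$ is injective on all stalks, then
$\Gamma(\Omega,\cF/\ell\cF)^U=\Gamma(\Omega,\cF)^U/\ell\,
\Gamma(\Omega,\cF)^U$.
\end{lemma}

\begin{proof}
Let $\chi$ be minimal in $\Omega$, and $U'=U\cap K_\chi$. An invariant
section on $\Omega$ is a pair $(s,t)$, where $s$ is an invariant section
on $\Omega\setminus U\chi$, where $t\in\cF_\chi^{U'}$, and where $s$ and
$t$ have the same image in $\cF_{\partial\chi}$. The map
$\cF_\chi^{U'}\to\cF_{\partial\chi}^{U'}$ is onto, so (i) follows by
induction on $\Omega$.

In (ii), only the lifting of sections needs proof. Given a section
$(\bar s,\bar t)$ of $\cF/\ell\cF$, lift $\bar s$ to $s$ by induction, and
$\bar t$ to $t\in\cF_\chi^{U'}$. Then $t-s=\ell u$ in
$\cF_{\partial\chi}$, with $u$ invariant. Lift $u$ to
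$\tilde u\in\cF_\chi^{U'}$, and replace $t$ with $t-\ell\tilde u$.
\end{proof}

\begin{lemma}\label{local}
Let $\vp$ be a proper face of $\delta$. Put $\cL'=\cL^{\delta/\vp}$ and
$\ell'=\ell_{\delta/\vp}$. There is an isomorphism of $A_\vp$-modules
$$
\cL^\delta_{\partial\vp}\cong\bR[V_\vp]\otimes
\big(\Gamma(\cL')/\ell'\,\Gamma(\cL')\big),
$$
under which $K_\vp$ acts on the first factor only.
\end{lemma}

\begin{proof}
Let $\psi\in\Omega_\vp$. The projection of $V_\psi$ to $V_\vp^\perp$ is
$V_{\psi/\vp}\oplus\bR\lambda$ for any $\lambda\in\psi/\vp$. So $\ell'$ is
non-zero in the domain $A_{\psi/\vp}$, and
$A_\psi=\bR[V_\vp]\otimes A_{\psi/\vp}/(\ell')$. The free
$A_\psi$-modules
$$
\cG_\psi=\bR[V_\vp]\otimes(\cL'/\ell'\cL')_{\psi/\vp}
$$
form an $N_\vp$-equivariant sheaf on $\Omega_\vp$, where $K_\vp$ acts on
the first factor and $W_\vp$ on the second. We have
$\cG_\delta=A_\delta$. For $\psi\notin W\delta$, Lemma \ref{sections} (ii)
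with $U=W_\psi$ shows that $\cG_\psi\to\cG_{\partial\psi}$ is a minimal
free cover. By descending induction, $\cG$ is equivariantly isomorphic to
the restriction of $\cL^\delta$. Now apply Lemma \ref{sections} (ii) to
all of $\cP_{\delta/\vp}$, with $U=W_\vp$.
\end{proof}

\section{Toroidal polytopes}

\subsection{}

An admissible polytope $\delta$ is {\it toroidal} if it is simple and
$W_v=W_\delta$ for every vertex $v$. Its faces $\vp$ are then toroidal,
with $W_\vp=W_\delta$. By Lemma \ref{faces} (ii), distinct translates of
a toroidal polytope have no common face.

Fix such a $\delta$, and put $r=\dim\delta$, $K=K_\delta$,
$N=N_\delta$, $\beta=\beta_\delta$. Let $\Sigma$ be its outer normal fan
in $V_\delta$, with cones $\sigma_\vp$. We use the following facts from
\cite[Sections 1 and 2]{Br1}. The ring $\PP(\Sigma)$ of piecewise
polynomial functions on a simplicial fan is its Stanley--Reisner ring.
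The generator $z_\rho$ is piecewise linear, equal to $1$ at the unit
vector of the ray $\rho$, and zero on the other rays. For our complete
fan, $\PP(\Sigma)$ is free over $\bR[V_\delta]$, and the map
$f\mapsto\sum_vf_v/e_v$ defines a perfect pairing with values in
$\bR[V_\delta]$. Here $e_v$ is the product of the linear forms
$\la v-v_i,\cdot\ra$ over the neighbours $v_i$ of $v$, divided by
$|\det(v-v_i)|$.

Let $x$ and $y$ be the projections of $a$ and $a+b$ to $V_\delta$. The
ring of sections of $\cA$ over the faces of $\delta$ is
$$
R(\delta)=S_\delta\otimes\bR[V_\delta]\otimes\PP(\Sigma),
$$
where the second factor consists of functions of $x$, and the third of
functions of $y$. Thus $\Gamma(\cA)=R(\delta)^K$. We put
$$
H(\delta)=R(\delta)^K/S_+R(\delta)^K.
$$
For regular group compactifications, this is the description of the
cohomology ring given in \cite{LP} and \cite{Br2}.

If $U$ is the stabilizer of a point of $V$, and
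$f\in\bR[V\times V]^{U\times U}$, put
$$
\Tr_U^W(f)=\sum_{(w_1,w_2)\in(W/U)^2}(w_1,w_2)\cdot
\frac{f}{D_U(a)D_U(b)}\ \in S.
$$
This does not depend on the sign of $D_U$. The ring $R(\delta)$ is free
over $\bR[V\times V]^{W_\delta\times W_\delta}$, hence over $S$, and
$$
\int_\delta f=\Tr^W_{W_\delta}\Big(\sum_v\frac{f_v}{e_v(y)}\Big)
$$
defines a perfect $S$-valued pairing on it. The pairing is $K$-invariant,
because the diagonal action of $K$ fixes
$D_{W_\delta}(a)D_{W_\delta}(b)$. So $R(\delta)^K$ is also free over $S$
with a perfect pairing, and $H(\delta)$ is a Poincar\'e module of degree
$n_\delta$.

\subsection{}\label{koszul}

For a face $\vp$, the ring $R(\vp)$ is obtained from $R(\delta)$ on
replacing $\Sigma$ with the closed star of $\sigma_\vp$. Put
$z_\vp=\prod_{\rho\subseteq\sigma_\vp}z_\rho$. Multiplication by $z_\vp$
maps $R(\vp)$ to $R(\delta)$, and $\int_\delta z_\vp f$ is a fixed positive
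multiple of $\int_\vp f$. Let
$$
R_p=\bigoplus_{\dim\vp=r-p}R(\vp),\qquad
M_p=R_p^K/S_+R_p^K.
$$
The stabilizer of $\vp$ in $K$ is $K_\vp$. So $M_p$ is the sum of the
$H(\vp)$ over the $K$-orbits of faces of codimension $p$.

Order the $K$-orbits of rays of $\Sigma$. Distinct conjugate facets are
disjoint, so this orders the rays of each cone in a $K$-invariant way.
The restriction maps, with the usual alternating signs, define an
equivariant differential $d:R_p\to R_{p+1}$. Given $K$-invariant numbers
$c_\rho>0$, we equip $R_p$ with the pairing
$$
\la f,f'\ra=\sum_\vp\Big(\prod_{\rho\subseteq\sigma_\vp}c_\rho\Big)
\int_\delta z_\vp f_\vp f'_\vp.
$$
The components of the adjoint $d^*$ are then the multiplications by
$c_\rho z_\rho$, with the same signs as in $d$. We have
\begin{equation}\label{homotopy}
dd^*+d^*d=\sum_\rho c_\rho z_\rho.
\end{equation}
Indeed, on $R(\vp)$ the diagonal part of $dd^*$ is the sum over the rays
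of $\sigma_\vp$, and that of $d^*d$ is the sum over the other rays of its
star. The remaining $z_\rho$ vanish in $R(\vp)$. The components between
distinct faces cancel by sign if the faces meet, and vanish otherwise.

\begin{lemma}\label{exact}
If $r\ge1$, then $H^p(M_\bullet)$ vanishes in degrees $<\nu(K)+r-p$.
\end{lemma}

\begin{proof}
Decompose $R_\bullet$ according to the monomials in the $z_\rho$. A
monomial whose support is a cone $\sigma$ contributes
$S_\delta\otimes\bR[V_\delta]$, tensored with the augmented cochain
complex of the closed star of $\sigma$ in the simplicial sphere defined
by $\Sigma$. This is acyclic unless $\sigma=0$, when the star is the whole
sphere. So $R_\bullet$ has cohomology only for $p=r$, equal to
$S_\delta\otimes\bR[V_\delta]$ twisted by the sign character of $K$. Hence
$R_\bullet^K$ is a free resolution of an $S$-module $Z$ that lives in
degrees $\ge\nu(K)$. Now
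$H^p(M_\bullet)=\operatorname{Tor}^S_{r-p}(Z,\bR)$, and the $i$-th term of
a minimal resolution of $Z$ is generated in degrees $\ge\nu(K)+i$.
\end{proof}

\subsection{}

We can now treat the toroidal case.

\begin{proposition}\label{toroidal}
If $\delta$ is toroidal, then $\ell$ polarizes $H(\delta)$.
\end{proposition}

\begin{proof}
We use induction on $n=n_\delta$, for all reflection groups at once. If
$r=0$, then $H(\delta)$ is the tensor square of the module in Theorem
\ref{flag}. So let $r\ge1$, and write
$$
\ell=\theta+\xi,\qquad\theta=\la\beta,a+b\ra,\qquad
\xi=\sum_\rho c_\rho z_\rho,
$$
where $c_\rho>0$ is the distance from $\beta$ to the hyperplane of the
facet with normal $\rho$. We use these numbers in \ref{koszul}.

\smallskip

{\it First case: $N\ne W$.} The polytope $\delta$ is also toroidal for
the group $N$, with a smaller value of $n$. The ring $R(\delta)^K$ is the
same for both groups. It is free over $\bR[V\times V]^{N\times N}$, and
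$\Tr^W_{W_\delta}=\Tr^W_N\circ\Tr^N_{W_\delta}$. So we are in the
situation of Lemma \ref{fibration}, where $B$ is the ring $H$ of the
point $\beta$, and $F$ is the ring $H(\delta)$ for the group $N$. Thus
$\theta+t\xi$ polarizes $M_0=H(\delta)$ for small $t>0$.

For $0<t<1$, the polytope $\beta+t(\delta-\beta)$ lies in $\delta^\circ$,
so it only meets walls through $\beta$. It is therefore toroidal, with
the same fan and the same groups as $\delta$, and its operator is
$\theta+t\xi$. By induction, $\theta+t\xi$ polarizes $M_1$ for $0<t\le1$.
We conclude by (\ref{homotopy}) and Lemma \ref{nakai}.

\smallskip

{\it Second case: $N=W$.} Now $\theta\in S_+$, so that $\ell=\xi$ on each
$M_p$. Also $n=2\nu(K)+r$. By induction $\ell$ polarizes $M_1$ and $M_2$.
By (\ref{homotopy}) and Lemma \ref{exact}, Lemma \ref{bochner} applies. It
remains to check (\ref{sign}) when $n$ is even.

The Gram matrix of an $S$-basis of $R(\delta)^K$ has constant non-zero
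determinant. So its signature is the same at all points of $V\times V$,
and at the origin it is that of $H(\delta)$. The group $K$ acts freely on
the vertices. The restriction map from $R(\delta)^K$ to the sum of the
$A_v$, over representatives $v$ of the orbits, is injective. Its image
contains each $z_vA_v$, so its cokernel is torsion. Hence at a general
point $(a,b)$ the form is diagonal, with entries
$$
\frac{|K|}{e_v(w_1a+w_2b)\,D(w_1a)\,D(w_2b)}\qquad(w_1,w_2\in K).
$$
Here $D=D_{W_\delta}$ is the product of the equations of the walls of
$K$. On the other hand, sorting monomials by their support gives
$R(\delta)\cong\bigoplus_\vp z_\vp A_\vp$ as a graded $K$-module. With
(\ref{split}) this yields
$$
\Hilb(H(\delta))=\sum_{\vp\bmod K}q^{r-\dim\vp}(1-q)^{\dim\vp}\,
\frac{K(q)^2}{K_\vp(q)}.
$$

Suppose that $K\ne1$. Take $b$ very small compared with $a$. Then the
sign of $e_v(w_1a+w_2b)$ does not depend on $w_2$, while
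$D(w_2b)=\det(w_2)D(b)$. So the signature is zero. The polynomial above
is divisible by $K(q)$, which vanishes at $q=-1$. So (\ref{sign}) holds.

If $K=1$, the polynomial above is the $h$-polynomial of the simple
polytope $\delta$. It equals $\sum_vq^{i(v)}$, where $i(v)$ is the number
of neighbours of $v$ at which a general linear form $\la\cdot,y\ra$ is
larger than at $v$. The sign of $e_v(y)$ is $(-1)^{i(v)}$, so (\ref{sign})
holds again.
\end{proof}

\section{Proof of the main theorem}

\subsection{}

We prove Theorem \ref{main}, together with the freeness of
$\Gamma(\cL^\delta)$ over $S$, by induction on $n=n_\delta$, for all
reflection groups at once. So we may assume these statements for all
proper faces of $\delta$, and for all links $\psi/\vp$ with
$\vp<\psi\le\delta$.

\begin{proposition}\label{stalks}
Let $\vp<\psi\le\delta$, $c=n_\psi-n_\vp$ and $g=g_{\psi,\vp}$. Then
$$
\Hilb(\overline{\cL^\psi_\vp})=g(q),\qquad
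\Hilb((\cL^\psi)^!_\vp)=q^cg(1/q)\Hilb(A_\vp),
$$
and the second formula also holds for the $K_\vp$-invariants of both
modules. In particular, the stalk is generated in degrees $<c/2$, and the
costalk lives in degrees $>c/2$.
\end{proposition}

\begin{proof}
Put $h=h_{\psi/\vp}$. This is the Poincar\'e polynomial of
$IH(\psi/\vp)$, a polarized module of degree $c-1$. By Lemma \ref{local},
$\overline{\cL^\psi_\vp}$ is the cokernel of $\ell'$ on this module, which
gives the first formula. By the same lemma and the freeness of
$\Gamma(\cL')$ over $S_\vp$, the module $\cL^\psi_{\partial\vp}$ has series
$(1-q)h\,\Hilb(A_\vp)$. The second formula follows, since
$g-(1-q)h=q^cg(1/q)$ by the symmetry of $h$. The same computation applies
to invariants, because $K_\vp$ acts on $\cL^\psi_\vp$ and on
$\cL^\psi_{\partial\vp}$ through the factor $\bR[V_\vp]$ only.
\end{proof}

\begin{lemma}\label{hom}
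Let $\psi,\psi'$ be faces of $\delta$, and let $f:\cL^\psi\to\cL^{\psi'}$
be a non-zero morphism of degree $e$. Assume that $\psi$ and $\psi'$ are
not conjugate, or that $f$ vanishes at $\psi$. Then
$2e>n_{\psi'}-n_\psi$.
\end{lemma}

\begin{proof}
Let $\chi$ be maximal such that $f_\chi\ne0$. Some generator of
$\cL^\psi_\chi$, of degree $k\le(n_\psi-n_\chi)/2$, has a non-zero image.
This image lies in the costalk, so $k+e\ge(n_{\psi'}-n_\chi)/2$. One of
the two inequalities is strict, since $\chi$ is not conjugate to both
$\psi$ and $\psi'$.
\end{proof}

In particular, an automorphism of $\cL^\delta$ that is the identity at
$\delta$ is trivial. So $\cL^\delta$ and $IH(\delta)$ are unique up to a
canonical isomorphism.

\subsection{}

Next we construct a resolution of $\delta$. Put $K=K_\delta$. Take the
common refinement, in $V_\delta$, of the normal fan of $\delta$ and the
chambers of $K$. Let $\Sigma$ be a $K$-stable barycentric subdivision of
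it. This simplicial fan carries a strictly convex piecewise linear
function, which we may average over $K$. After a dilation and a
translation, we obtain a $K$-stable polytope
$\delta'\subset\delta^\circ$ with normal fan $\Sigma$.

Every wall that meets $\delta'$ belongs to $N_\delta$, so $\delta'$ is
admissible, with $W_{\delta'}=W_\delta$ and $K_{\delta'}=K$. No reflection
of $K$ fixes a vertex of $\delta'$, since the normal cone of that vertex
lies in a chamber. So $\delta'$ is toroidal. For the same reasons
$(1-t)\delta+t\delta'$ is toroidal, with fan $\Sigma$, for $0<t\le1$.

For a face $\psi$ of $\delta'$, let $\pi(\psi)$ be the face of $\delta$
whose normal cone is the smallest one containing that of $\psi$. This
extends to an equivariant order-preserving map
$\pi:\cP_{\delta'}\to\cP_\delta$. We have $E_\psi\subseteq E_{\pi(\psi)}$
and $W_\psi\subseteq W_{\pi(\psi)}$, whence maps $A_{\pi(\psi)}\to A_\psi$.
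For a sheaf $\cF$ on $\cP_{\delta'}$, put
$$
(\pi_*\cF)_\vp=\Gamma(\{\psi\mid\pi(\psi)\ge\vp\},\cF)^{W_\vp}.
$$
Since $W_\chi\subseteq W_\vp$ for $\chi\ge\vp$, this is a sheaf, and
$$
(\pi_*\cF)_{\partial\vp}=\Gamma(\pi^{-1}\Omega_\vp,\cF)^{W_\vp},\qquad
\Gamma(\pi_*\cF)=\Gamma(\cF).
$$
Let $\cF_0=\pi_*\cA$. Let $\cF_1$ be the direct image of the sum of the
sheaves $\cA$ of the facets of $\delta'$, one from each $K$-orbit,
extended by zero. With the notation of \ref{koszul} for $\delta'$, we have
$\Gamma(\cF_p)=R_p^K$.

\begin{lemma}\label{pure}
The sheaves $\cF_0$ and $\cF_1$ are pure.
\end{lemma}

\begin{proof}
Let $\vp$ be a face of $\delta$, and $\Sigma_\vp$ the subfan of $\Sigma$
that subdivides its normal cone. By Lemma \ref{faces} (ii), the
translates of $\delta$ with face $\vp$ form one $W_\vp$-orbit. Hence
$$
(\cF_0)_\vp=\big(S_\delta\otimes\bR[V_\delta]\otimes
\PP(\Sigma_\vp)\big)^{K\cap W_\vp}.
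$$
For $\cF_1$, replace $\PP(\Sigma_\vp)$ with the sum of the rings $\PP$ of
the closed stars in $\Sigma_\vp$ of its rays. The modules
$(\cF_p)_{\partial\vp}$ are obtained in the same way from the boundary of
$\Sigma_\vp$. Restriction of a Stanley--Reisner ring to a subcomplex is
onto, so both sheaves are flabby.

For $\vp\ne\delta$, the fan $\Sigma_\vp$ is the cone over a triangulated
ball. Its ring and those of the closed stars are Cohen--Macaulay of the
same dimension \cite[Chapter II]{St2}. They are finite, hence free, over
$\bR[V_\delta\cap V_\vp^\perp]$. So, before invariants are taken, our
modules are free over $\bR[E_\vp]^{W_\delta\times W_\delta}$, and hence
over $A_\vp$. The group $K\cap W_\vp$ acts $A_\vp$-linearly, so its
invariants are free as well. Finally, $K_\vp$ acts only on the tensor
factor $\bR[V_\vp]$ of $\bR[V_\delta]$, and this factor lies in $A_\vp$.
\end{proof}

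The stalks of $\cF_0$ and $\cF_1$ at $\delta$ are $A_\delta$ and $0$. By
Lemma \ref{decomp} we may therefore write
\begin{equation}\label{dt}
\cF_0=\cL^\delta\oplus\bigoplus\cL^\psi(-k),\qquad
\cF_1=\bigoplus\cL^\psi(-k),
\end{equation}
where each sum runs over a finite family of pairs $(\psi,k)$ with
$\psi<\delta$. So $\Gamma(\cL^\delta)$ is free over $S$, and $IH(\delta)$
is a direct summand of $M_0=H(\delta')$ as an $\bR[\ell]$-module.

\subsection{}

Put $\eta=\ell_{\delta'}$. By Proposition \ref{toroidal}, applied to the
polytopes $(1-t)\delta+t\delta'$ and their facets, every positive
combination of $\ell$ and $\eta$ polarizes $M_0$ and $M_1$. Since
$\delta'\subset\delta^\circ$, we have
$$
\ell-\eta=\sum_\rho c_\rho z_\rho\quad\text{with all }c_\rho>0.
$$
We use these numbers in \ref{koszul}. Then Lemma \ref{support} applies.
The maps $d$ and $d^*$ are given by restriction and by multiplication by
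the $c_\rho z_\rho$, so they come from morphisms between $\cF_0$ and
$\cF_1$.

Consider a summand $\cL^\psi(-k)$ of $\cF_1$. By HL for $\psi$, all cyclic
summands of $IH(\psi)(-k)\subseteq M_1$ have level
$$
j=n_\psi+2k-(n-1).
$$
The component of $d$ from $\cL^\delta$ to this summand is a morphism
$\cL^\delta\to\cL^\psi$ of degree $-k$. By Lemma \ref{hom}, it vanishes
unless $j\le0$. The component of $d^*$ from this summand to $\cL^\delta$
has degree $k+1$, and it vanishes unless $j\ge0$. Denoting by
$\mathrm{pr}$ the projection $M_0\to IH(\delta)$, we obtain
\begin{equation}\label{levels}
d(IH(\delta))\subseteq P_0M_1,\qquad \mathrm{pr}(d^*P_{-1}M_1)=0.
\end{equation}
Now $\Gr_jIH(\delta)$ is a direct summand of $\Gr_jM_0$. For $j>0$ it is
killed by $d$, so it is zero by the injectivity in Lemma \ref{support}.
For $j<0$ it is the image of $\Gr_{j-1}M_1$ under $\mathrm{pr}\circ d^*$,
by the surjectivity in that lemma, so it is zero as well. Thus all cyclic
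summands of $IH(\delta)$ have level $0$. This is assertion (ii).

In particular, $IH(\delta)$ lies in $P_0M_0$ and embeds in $\Gr_0M_0$. By
(\ref{levels}), the map $\eta=-d^*d:\Gr_0M_0\to\Gr_2M_0$ vanishes on it.
Theorem \ref{rel} (ii) with $j=0$ shows that the restriction of the form
of $M_0$ to $IH(\delta)$ satisfies (iii). By the primitive decomposition
this restriction is non-degenerate. We rescale it by a positive number so
that $\la1,\ell^n\ra=1$, where $1\in IH^0(\delta)=M_0^0$ is the unit.

To complete (i), we check that the form does not depend on our choices.
Let $\iota,\iota':\cL^\delta\to\cF_0$ be morphisms of degree zero that are
the identity at $\delta$. By Lemma \ref{hom}, $\iota-\iota'$ has non-zero
components only in summands $\cL^\psi(-k)$ with $n_\psi+2k<n$. So it maps
$IH(\delta)$ to $P_{-1}M_0$, which is orthogonal to $P_0M_0$. Hence
$\iota$ and $\iota'$ induce the same form. Next, the fans of two
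resolutions are refined by that of a third. A refinement gives a morphism
of the sheaves $\cF_0$ that is the identity at $\delta$. The induced
homomorphism of the rings $H$ preserves $\ell^n$, which spans their top
degree. So it preserves the normalized forms.

The local part of (iv) is in Proposition \ref{stalks}. For the global
part, (\ref{split}) and the symmetry of the polynomials $U(q)$ give
\begin{equation}\label{orbit}
\frac{\Hilb(A_\vp^{K_\vp})}{\Hilb(S)}
=\frac{(1-q)^{\dim\vp}\,W(q)^2}{W_\vp(q)^2K_\vp(q)}=q^{n_\vp}p_\vp(1/q).
\end{equation}
By Lemma \ref{sections} (i), Proposition \ref{stalks} and the freeness of
$\Gamma(\cL^\delta)$,
\begin{equation}\label{count}
\Hilb(IH(\delta))=\sum_{\vp\in\cP_\delta/W}
q^{n_\vp}p_\vp(1/q)\cdot q^{n-n_\vp}g_{\delta,\vp}(1/q)=q^nh_\delta(1/q).
\end{equation}
By (ii) the left side is symmetric of degree $n$, so it equals
$h_\delta(q)$. This completes the proof of Theorem \ref{main}. \qed

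\section{Examples}

\subsection{}

Let $W=1$. Then $A_\vp$ is the ring of polynomial functions on the normal
cone of $\vp$, tensored with a polynomial ring that does not depend on
$\vp$. So $\cL^\delta$ is obtained from the minimal extension sheaf of the
normal fan by extension of scalars. The polynomial $h_\delta$ is Stanley's
generalized $h$-polynomial \cite{St1} of the dual polytope, and Theorem
\ref{main} is Karu's theorem.

\subsection{}\label{geom}

Let $W$ be the Weyl group of $G$ and $\delta$ a lattice polytope. Then
$IH^k(\delta)$ and $IH^{2k}(X_\delta)$ have the same dimension, and the
same holds for the local groups. Indeed, by \cite[Section 5]{BJ}, the
orbit attached to $\vp$ has dimension $n_\vp$. Its isotropy group has rank
$2\dim V-\dim\vp$ and Weyl group $W_\vp\times W_\vp\times K_\vp$, and its
link is the reductive variety of a multiple of $\delta/\vp$. Put $q=t^2$.
By induction and \cite[Proposition 4.2]{BJ}, the local Poincar\'e
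polynomials of $X_\delta$ are the $g_{\delta,\vp}$. By (\ref{orbit}), the
formula displayed after \cite[Proposition 4.1]{BJ} then becomes the sum
(\ref{count}). This comparison is one of Betti numbers; we do not
construct a functorial isomorphism.

(In the arXiv version of \cite{BJ}, the factor $q^{\nu(K_\vp)}$ of $p_\vp$
is lost when $t$ is replaced with $1/t$ in that formula. The next example
shows that it is needed.)

\subsection{}

Let $W=\{\pm1\}$ act on $\bR$. For $\delta=[-1,1]$ we find
$$
h_\delta=(q^3-q)+(1+q)^2=1+q+q^2+q^3,
$$
as expected for the compactification $\bP^3$ of $\operatorname{PGL}_2$.
For $\delta=[0,1]$ we find $g_{\delta,0}=1+q$ and
$h_\delta=1+2q+2q^2+q^3$. These are the polynomials of the projective
cone over $\bP^1\times\bP^1$.

\subsection{}

Let $W$ be the symmetry group of a regular $m$-gon $\delta$, and write
$[m]=1+q+\dots+q^{m-1}$. The link of an edge is a point, and that of a
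vertex is a symmetric segment. So all $g_{\delta,\vp}$ equal $1$, and
$$
h_\delta=q^m(q^2-1)(q^m-1)+(q^3-q+1)[m]^2.
$$
For $m=3$ this is the Poincar\'e polynomial of $\bP^8$, the
projectivization of the space of $3\times3$ matrices. For $m=5$ there is
no algebraic group, and the coefficients are
$$
1,\ 1,\ 1,\ 2,\ 3,\ 3,\ 3,\ 3,\ 3,\ 2,\ 1,\ 1,\ 1.
$$

\subsection{}

Finally, let $\delta$ be the regular icosahedron, with $W$ of type $H_3$.
Then $W(q)=[2][6][10]$ and $n=33$. The pairs $(W_\vp,K_\vp)$ for a
triangle, an edge and a vertex are $(1,A_2)$, $(A_1,A_1)$ and
$(I_2(5),1)$. The link of a vertex $v$ is the pentagon, so that
$g_{\delta,v}=1+q^3+q^4$, and the other local polynomials equal $1$. The
dimensions of $IH^k(\delta)$ for $0\le k\le16$ are
$$
1,\ 1,\ 1,\ 2,\ 4,\ 6,\ 7,\ 9,\ 12,\ 15,\ 17,\ 19,\ 21,\ 24,\ 25,\ 26,\ 26.
$$
Their successive differences are in turn the local Betti numbers at a
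vertex of the $600$-cell, for the group of type $H_4$.

\end{document}
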